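\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}

\title[Rationality of Severi--Brauer bundles]{Rationality of Severi--Brauer bundles over surfaces and Sklyanin planes}
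\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the rationality problem for Severi--Brauer bundles over complex surfaces. We prove that a Brauer class of negative Kodaira dimension and order at least four on a rational surface has a rational Severi--Brauer bundle. The same holds for classes of any order ramified along a plane cubic, in particular for Sklyanin planes finite over their centre. As a consequence, all relative symmetric powers of a rational elliptic surface are rational. For classes of odd prime order on irrational ruled surfaces, and on the projective line over a non-closed field, we also prove a converse under a hypothesis on the monodromy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Brauer classes on surfaces have played a part in rationality questions since the work of Artin and Mumford \cite{AM72}. A class of order two gives a conic bundle, and the rationality of these threefolds has been studied in depth \cite{Bea77, Sho84}. A class of higher order gives a bundle of Severi--Brauer varieties. Models of such bundles were constructed in \cite{Art82, Mae97}, but much less is known about their birational types.

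Let $K$ be the function field of a complex surface and let $\alpha\in\Br(K)$ have order $n$. The division algebra of class $\alpha$ has degree $n$ \cite{dJ04}, so its Severi--Brauer variety spreads out to a complex variety $Y_\alpha$ of dimension $n+1$. Chan and Ingalls \cite{CI05} attach to $\alpha$ a Kodaira dimension $\kappa(\alpha)$. The classes with $\kappa(\alpha)=-\infty$ are the noncommutative counterparts of rational and ruled surfaces, and the basic examples are the Sklyanin planes which are finite over their centre. It is natural to ask whether $Y_\alpha$ reflects this.

\begin{question}\label{q:main}
Assume that $K$ is rational and $\kappa(\alpha)=-\infty$. Is $Y_\alpha$ a rational variety?
\end{question}

For $n=2$ the answer is negative. A smooth cubic threefold is birational to a conic bundle over $\PP^2$ with quintic discriminant, and it is irrational \cite{CG72}. For $n=3$, Kresch and Tschinkel \cite{KT20} proved that $Y_\alpha$ is not stably rational if $\alpha$ is ramified along a very general plane curve of degree at least six. Those classes have Kodaira dimension two, so their theorem does not reach Question~\ref{q:main}. We know of no earlier answer for general $n$, even when $\alpha$ is ramified along a smooth plane cubic.

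Our main result answers Question~\ref{q:main} for all $n\geq 4$.

\begin{theorem}[See Theorem~\ref{thm:negative} and Corollary~\ref{cor:converse}]\label{thm:intro}
Let $K$ be the function field of a complex surface and let $\alpha\in\Br(K)$ have order $n$.
\begin{enumerate}
\item[(i)] If $n\geq4$ and $\kappa(\alpha)=-\infty$, then $Y_\alpha$ is birational to $B\times\PP^n$ for a curve $B$. If $K$ is rational, then $Y_\alpha$ is rational.
\item[(ii)] If $n=3$ and $\kappa(\alpha)=-\infty$, then the same holds, except possibly when $K\simeq\CC(\PP^2)$ and $\alpha$ is ramified along a plane quartic.
\item[(iii)] Conversely, let $K=\CC(B\times\PP^1)$ with $B$ of positive genus. Assume that $n$ is an odd prime which does not divide the order of the monodromy group of the ramification curve over $B$. If $Y_\alpha$ is stably birational to $B$, then $\kappa(\alpha)=-\infty$.
\end{enumerate}
\end{theorem}

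We do not decide the quartic case in (ii), and we do not prove a converse over rational surfaces.

The proof has two steps. Using the minimal model program for orders, we find a ruling whose general fibre meets the ramification curve in at most two points. We then show that every class on $\PP^1$ with two ramification points and trivial value at a rational point comes from one explicit $\PP^{n-1}$-bundle over $\Gm$, by twisting with a dihedral Galois action. The dihedral action on this bundle is birationally linear, so that all its twists are rational.

The difficulty is that the two ramification points are usually conjugate over the function field of the base. When they are rational, the algebra is cyclic and $Y_\alpha$ is given by a norm equation which can be solved for the coordinate on $\PP^1$. For a smooth cubic they are not rational. The algebra is still cyclic when $n$ is odd \cite{VdB97}, but cyclicity alone does not imply rationality, as conic bundles show. Our construction avoids cyclic presentations and works over any field of characteristic zero. It leads to the following analogue of Iskovskikh's criterion \cite{Isk79} for conic bundle surfaces.

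\begin{proposition}[See Corollary~\ref{cor:criterion}]
Let $k$ be a field of characteristic zero. Let $\alpha\in\Br(k(\PP^1))$ have odd prime order $p$ and be ramified at $r<p$ geometric points. Then $Y_\alpha$ is rational over $k$ if and only if it is stably rational over $k$, if and only if $r\leq2$ and $\alpha$ vanishes at some $k$-point.
\end{proposition}

Dihedral groups are known to be relevant to these algebras. They enter Van den Bergh's proof of cyclicity \cite{VdB97}, which is the closest earlier work, and the description of noncommutative rational surfaces by symmetric difference operators \cite{Rai16}. The obstruction used in part (iii) is the vertical Brauer group of a pencil of Severi--Brauer varieties, as in \cite{CSD94}.

\subsection*{Applications}
A three-dimensional Sklyanin algebra which is finite over its centre defines a division algebra over $\CC(\PP^2)$, unramified away from a smooth cubic \cite{Art92}. By Corollary~\ref{cor:cubic}, its Severi--Brauer variety is rational over $\CC$.

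A second application concerns a rational elliptic surface, possibly without a section. The Abel--Jacobi maps make its relative symmetric powers into Severi--Brauer bundles over its Jacobians of various degrees. We deduce that all these symmetric powers are rational (Corollary~\ref{cor:halphen}).

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} collects the facts we need about residues, Severi--Brauer varieties and minimal models. In Section~\ref{sec:dihedral} we construct the dihedral bundle and prove rationality for two ramification points. In Section~\ref{sec:surfaces} we apply this to surfaces. Section~\ref{sec:converse} contains the converse statements.

\section{Preliminary results}\label{sec:prelim}

All fields have characteristic zero, and $\Gamma_k$ is the absolute Galois group of $k$. The facts in the first two subsections can be found in \cite{GS17, CS21}.

\subsection{Residues}
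A discrete valuation $v$ of a field $K$, with residue field $k_v$ of characteristic zero, defines a residue map $\partial_v\colon\Br(K)\to H^1(k_v,\Q/\Z)$. If $w$ extends $v$ to a field $K'\supset K$ with ramification index $e$, then
\begin{equation}\label{eq:restriction}
\partial_w(\alpha_{K'})=e\cdot\partial_v(\alpha)|_{k_w}.
\end{equation}
Let $v$ be trivial on a subfield $k$. For $\chi\in H^1(k,\Q/\Z)$ and $f\in K^*$, the cyclic class $(\chi,f)$ satisfies
\begin{equation}\label{eq:symbol}
\partial_v(\chi,f)=v(f)\cdot\chi|_{k_v}.
\end{equation}
We identify $\Z/n\Z$ with the $n$-torsion of $\Q/\Z$. If $K$ is stably rational over $k$, then a class with zero residue at all discrete valuations trivial on $k$ comes from $\Br(k)$.

For the projective line we have Faddeev's exact sequence
\begin{equation}\label{eq:faddeev}
0\to\Br(k)\to\Br(k(\PP^1))\xrightarrow{(\partial_P)}\bigoplus_P H^1(k(P),\Q/\Z)\to H^1(k,\Q/\Z)\to0.
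\end{equation}
Here $P$ runs over the closed points, and the last map is the sum of the corestrictions.

\begin{definition}
The \emph{ramification degree} $r(\alpha)$ of $\alpha\in\Br(k(\PP^1))$ is the sum of the degrees of the points $P$ with $\partial_P(\alpha)\neq0$. We call $\alpha$ \emph{normalised} if it is unramified with value zero at some $k$-point.
\end{definition}

By \eqref{eq:faddeev}, $r(\alpha)$ is never equal to $1$, and a normalised class with $r(\alpha)=0$ is zero. Thus
\begin{equation}\label{eq:two}
r(\alpha)\geq2\quad\text{for every non-zero normalised class }\alpha.
\end{equation}
If $k$ is the function field of a complex curve, then $\Br(k)=0$ by Tsen's theorem, and every class is normalised.

\subsection{Severi--Brauer varieties}
Among the Severi--Brauer varieties over $K$ of class $\alpha$ there is a smallest one. Its dimension is one less than the index of $\alpha$, and the index is a multiple of the order. Every other Severi--Brauer variety of class $\alpha$ is birational to the product of the smallest one with a projective space. For any such variety $Y$, the kernel of $\Br(K)\to\Br(K(Y))$ is generated by $\alpha$ \cite{Ami55}.

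If $K$ is the function field of a variety over $k$, we write $Y_\alpha$ for any $k$-variety with the same function field as the smallest Severi--Brauer variety of class $\alpha$.

\subsection{Brauer classes on surfaces}
Let $S$ be a smooth projective complex surface and let $\alpha\in\Br(\CC(S))$. The residue along an irreducible curve $C$ defines a cyclic cover of the normalisation of $C$. Its degree $e_C$ is the \emph{ramification index} along $C$. The \emph{ramification curve} is the union of the curves with $e_C>1$, and we put
\[
\Delta=\sum_C\Big(1-\frac1{e_C}\Big)C.
\]
The cover of $C$ is \'etale over the points of $C$ at which the ramification curve is smooth \cite[\S3]{AM72}. If $S$ is rational, then $\Br(S)=0$, so the order of $\alpha$ is the least common multiple of the $e_C$.

\begin{definition}[\cite{CI05}]\label{def:terminal}
The model $S$ is \emph{terminal} for $\alpha$ if the ramification curve has only nodes, and the following holds at each node. The indices $e\leq e'$ of the two branches satisfy $e\mid e'$, and both cyclic covers have ramification index $e$ over the node.
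\end{definition}

The next statement combines the minimal model program for orders with log abundance for surfaces.

\begin{theorem}[\cite{CI05}]\label{thm:CI}
Every class $\alpha$ has a terminal model $S$, and the Iitaka dimension $\kappa(\alpha)$ of $K_S+\Delta$ does not depend on the terminal model. If $\kappa(\alpha)=-\infty$, then there is a terminal model of one of the following types:
\begin{enumerate}
\item[(a)] $S$ is a $\PP^1$-bundle over a curve $B$, and $(K_S+\Delta)\cdot F<0$ for a fibre $F$;
\item[(b)] $S=\PP^2$ and $\deg\Delta<3$.
\end{enumerate}
\end{theorem}

\section{Dihedral Severi--Brauer bundles}\label{sec:dihedral}

\subsection{Quasi-periodic sequences}
Fix a field $k$ and an integer $n\geq2$. Let $V$ be the vector bundle on $\Gm$ whose fibre at $z$ consists of the sequences $(y_i)_{i\in\Z}$ with
\[
y_{i+n}=z\,y_i\quad\text{for all }i.
\]
It has rank $n$ and is trivialised by $y_0,\dots,y_{n-1}$. Let $Q\to\Gm$ be the bundle of lines in $V$. Define automorphisms of the total space of $V$ by
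\[
\rho\big(z,(y_i)\big)=\big(z,(y_{i+1})\big),\qquad
\sigma\big(z,(y_i)\big)=\big(z^{-1},(y_{-i})\big).
\]
We have $\sigma^2=1$ and $\sigma\rho\sigma=\rho^{-1}$, and $\rho^n$ is multiplication by $z$ on the fibre at $z$. Hence the dihedral group $D_n=\langle\rho,\sigma\rangle$ of order $2n$ acts on $Q$. It acts on the base by $z\mapsto z^{\pm1}$, through the character $\operatorname{sgn}\colon D_n\to\{\pm1\}$ with kernel $\langle\rho\rangle$.

\begin{lemma}\label{lem:linear}
The variety $Q$ is $D_n$-equivariantly birational to a linear representation of dimension $n$.
\end{lemma}

\begin{proof}
The ratio $u_i=y_{i+1}/y_i$ depends only on $i$ modulo $n$. These ratios determine the sequence up to a scalar, and $z=u_0\cdots u_{n-1}$. Thus they identify the open subset of $Q$ where no $y_i$ vanishes with $\Gm^n$. We have
\[
\rho^*u_i=u_{i+1},\qquad \sigma^*u_i=y_{-i-1}/y_{-i}=u_{-i-1}^{-1}.
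\]
The Cayley transforms $v_i=(u_i-1)/(u_i+1)$ also generate $k(Q)$, and they satisfy $\rho^*v_i=v_{i+1}$ and $\sigma^*v_i=-v_{-i-1}$.
\end{proof}

\subsection{Twisted forms}
Let $\varphi\colon\Gamma_k\to D_n$ be a continuous homomorphism. For a quasi-projective $D_n$-variety $X$ over $k$, we write $X_\varphi$ for the $k$-form of $X$ on whose geometric points $\gamma\in\Gamma_k$ acts by $x\mapsto\varphi(\gamma)(\gamma x)$. Twisting is functorial for equivariant maps.

Put $T_\varphi=(\Gm)_\varphi$. This curve depends only on $\operatorname{sgn}\circ\varphi$, and it has the $k$-point $z=1$. The morphism $Q_\varphi\to T_\varphi$ becomes a trivial $\PP^{n-1}$-bundle over a finite extension of $k$, so it is a Severi--Brauer scheme. Let $\beta_\varphi\in\Br(T_\varphi)$ be its class, that is, the image of the corresponding $\operatorname{PGL}_n$-torsor under the coboundary map.

\begin{lemma}\label{lem:twist}
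For every $\varphi$ the following hold.
\begin{enumerate}
\item[(i)] The variety $Q_\varphi$ is rational over $k$.
\item[(ii)] The class $\beta_\varphi$ vanishes at $z=1$.
\item[(iii)] If $\varphi=\rho^\chi$ for a character $\chi\colon\Gamma_k\to\Z/n\Z$, then $T_\varphi=\Gm$ and $\beta_\varphi=(\chi,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{lem:linear}, $Q_\varphi$ is birational to a twist of a linear representation. Such a twist is an affine space by Hilbert's Theorem 90.

(ii) The constant sequence $y_i=1$ is a $D_n$-fixed point of $Q$ over $z=1$. It gives a $k$-point of the corresponding fibre of $Q_\varphi$.

(iii) Let $a(\gamma)\in\{0,\dots,n-1\}$ represent $\chi(\gamma)$. The cocycle defining the generic fibre lifts to the matrices $\rho^{a(\gamma)}\in\operatorname{GL}_n(k(z))$. Since $\rho^n=z$, its coboundary is
\[
(\gamma,\gamma')\longmapsto z^{(a(\gamma)+a(\gamma')-a(\gamma\gamma'))/n}.
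\]
This is the standard cocycle of the cyclic class $(\chi,z)$.
\end{proof}

\subsection{Classes with two ramification points}

\begin{theorem}\label{thm:two}
Let $\alpha\in\Br(k(\PP^1))$ be a normalised class of order $n$ with $r(\alpha)\leq2$. Then $Y_\alpha$ is birational to $\PP^n$ over $k$.
\end{theorem}

\begin{proof}
The case $\alpha=0$ is clear, so by \eqref{eq:two} we may assume that $r(\alpha)=2$. Let $Z\subset\PP^1$ be the ramification locus, let $P_0,P_\infty$ be its geometric points, and let $P_1$ be a $k$-point at which $\alpha$ vanishes. Let $\varepsilon\colon\Gamma_k\to\{\pm1\}$ describe the Galois action on $\{P_0,P_\infty\}$, and let $L$ be the fixed field of its kernel.

There is a unique coordinate $z$ on $\PP^1_L$ with values $0,1,\infty$ at $P_0,P_1,P_\infty$. By uniqueness,
\[
z(\gamma x)=\gamma(z(x))^{\varepsilon(\gamma)}
\]
for every geometric point $x$ and every $\gamma\in\Gamma_k$. Hence $z$ identifies $\PP^1\setminus Z$ with $T_\varphi$ for any $\varphi$ such that $\operatorname{sgn}\circ\varphi=\varepsilon$.

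Let $\chi\colon\Gamma_L\to\Z/n\Z$ be the residue of $\alpha_L$ at $P_0$. We claim that there is such a $\varphi$ whose restriction to $\Gamma_L$ is $\rho^\chi$. If $L=k$ there is nothing to prove. Otherwise $Z$ is a closed point with residue field $L$, and $\partial_Z(\alpha)=\chi$ by \eqref{eq:restriction}. By \eqref{eq:faddeev}, the corestriction of $\chi$ to $k$ vanishes.

Choose $\tau\in\Gamma_k\setminus\Gamma_L$. Corestriction of characters is composition with the transfer, which sends $\gamma\in\Gamma_L$ to $\gamma\cdot\tau\gamma\tau^{-1}$ and sends $\tau$ to $\tau^2$. Therefore
\[
\chi(\tau\gamma\tau^{-1})=-\chi(\gamma),\qquad\chi(\tau^2)=0.
\]
These identities show that the formulas
\[
\varphi(\gamma)=\rho^{\chi(\gamma)},\qquad\varphi(\gamma\tau)=\rho^{\chi(\gamma)}\sigma\qquad(\gamma\in\Gamma_L)
\]
define a homomorphism $\Gamma_k\to D_n$. This proves the claim.

We now compare $\alpha$ with $\beta_\varphi$. Both classes are unramified away from $Z$, and both vanish at $P_1$, the second by Lemma~\ref{lem:twist}(ii). Over $L$ both have residue $\chi$ at $P_0$, by Lemma~\ref{lem:twist}(iii) and \eqref{eq:symbol}. The closed point of $\PP^1_k$ below $P_0$ has residue field $L$, so by \eqref{eq:restriction} the two residues at this closed point agree. Thus $\alpha-\beta_\varphi$ is normalised and has ramification degree at most one. By \eqref{eq:two}, $\alpha=\beta_\varphi$.

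The generic fibre of $Q_\varphi\to T_\varphi$ is therefore a Severi--Brauer variety of class $\alpha$ and dimension $n-1$. It is the smallest one because $\alpha$ has order $n$. Hence $Y_\alpha$ is birational to $Q_\varphi$, and we conclude by Lemma~\ref{lem:twist}(i).
\end{proof}

\section{Classes of negative Kodaira dimension}\label{sec:surfaces}

In this section we work over $\CC$.

\subsection{Plane cubics}

\begin{lemma}\label{lem:projection}
Let $\alpha\in\Br(\CC(\PP^2))$ be a non-zero class whose ramification curve has degree $d$. Then there is an isomorphism $\CC(\PP^2)\simeq k(\PP^1)$, with $k=\CC(t)$, for which $r(\alpha)\leq d-1$. In particular, $d\geq3$.
\end{lemma}

\begin{proof}
The ramification curve $R$ is non-empty since $\Br(\PP^2)=0$. Blow up a smooth point $o\in R$. The exceptional curve $E$ meets the strict transform of $R$ in one point, and the cyclic cover of $E$ given by the residue is \'etale away from this point. As $\A^1$ is simply connected, the residue along $E$ is zero.

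Now consider the ruling given by the lines through $o$. A general such line meets $R$ in $d-1$ further points, so $r(\alpha)\leq d-1$. The last statement follows from \eqref{eq:two}.
\end{proof}

\begin{corollary}\label{cor:cubic}
Let $\alpha\in\Br(\CC(\PP^2))$ be unramified away from a curve of degree at most three. Then every Severi--Brauer variety of class $\alpha$ has a function field which is rational over $\CC$.
\end{corollary}

\begin{proof}
We may assume that $\alpha\neq0$, and it suffices to treat $Y_\alpha$. By Lemma~\ref{lem:projection} and Theorem~\ref{thm:two}, its function field is purely transcendental over $\CC(t)$.
\end{proof}

\begin{example}
Let $C\subset\PP^2$ be a smooth cubic. Every connected cyclic \'etale cover of $C$ of degree $n$ is the residue cover of a class of order $n$ ramified only along $C$ \cite[\S3]{AM72}. Corollary~\ref{cor:cubic} therefore gives rational Severi--Brauer bundles with smooth cubic discriminant for every $n\geq2$.
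\end{example}

\subsection{Minimal models}
We treat the two cases of Theorem~\ref{thm:CI} in turn. The numerical possibilities are known from the classification in \cite{CI05}; we include the short arguments needed here.

\begin{lemma}\label{lem:ruled}
In case \textup{(a)} of Theorem~\ref{thm:CI}, put $k=\CC(B)$. If $\alpha$ has order $n\geq3$, then $r(\alpha)=2$.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_r$ be the ramification indices at the points where a general fibre meets the ramification curve, so that $r=r(\alpha)$. Since $\Br(k)=0$, their least common multiple is $n$. We have $r\geq2$ by \eqref{eq:two}, and
\[
\sum_{i=1}^r\Big(1-\frac1{e_i}\Big)<2.
\]
Hence $r\leq3$. If $r=3$, then the indices are $(2,2,e)$ with $e\geq 2$, or $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$.

In the first case $e>2$ because $n\geq3$, and so $r(2\alpha)=1$. In the other three cases we have $r(3\alpha)=1$, $r(4\alpha)=1$ and $r(6\alpha)=1$ respectively. Each of these contradicts \eqref{eq:two}.
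\end{proof}

\begin{lemma}\label{lem:plane}
In case \textup{(b)} of Theorem~\ref{thm:CI}, let $d$ be the degree of the ramification curve and let $n$ be the order of $\alpha$. If $n\geq4$, then $d=3$. If $n=3$, then $d=3$ or $d=4$.
\end{lemma}

\begin{proof}
We have $d\geq3$ by Lemma~\ref{lem:projection}. If $n=3$, then $\deg\Delta=2d/3<3$, so $d\leq4$.

Assume that $n\geq4$. Any two plane curves meet, so by Definition~\ref{def:terminal} the ramification indices are totally ordered by divisibility. The largest is $n$. Let $e$ be the largest index smaller than $n$, with $e=1$ if there is none. The class $e\alpha$ is non-zero and is ramified precisely along the components of index $n$. By Lemma~\ref{lem:projection}, these components have total degree at least three. Thus
\[
3>\deg\Delta\geq3\Big(1-\frac1n\Big)+\frac{d-3}{2}\geq\frac94+\frac{d-3}2,
\]
and $d\leq4$.

Suppose that $d=4$. The indices cannot all equal $n$, since $4(1-1/n)\geq3$. So the ramification curve is the union of a cubic of index $n$ and a line of index $e\geq2$. The inequality $\deg\Delta<3$ becomes $3/n>1-1/e\geq1/2$, hence $n<6$. As $e$ is a proper divisor of $n$, we get $n=4$ and $e=2$. The line meets the cubic transversally, so by Definition~\ref{def:terminal} its double cover has exactly three branch points. This is impossible.
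\end{proof}

\begin{theorem}\label{thm:negative}
Let $K$ be the function field of a complex surface, and let $\alpha\in\Br(K)$ have order $n\geq3$ and $\kappa(\alpha)=-\infty$. If $n=3$, assume that there is no isomorphism $K\simeq\CC(\PP^2)$ for which the ramification curve is a quartic. Then $K\simeq\CC(B\times\PP^1)$ for a smooth projective curve $B$, and $Y_\alpha$ is birational to $B\times\PP^n$. In particular, $Y_\alpha$ is rational if $K$ is rational.
\end{theorem}

\begin{proof}
Choose a model as in Theorem~\ref{thm:CI}. In case (a), apply Lemma~\ref{lem:ruled} and then Theorem~\ref{thm:two} over $\CC(B)$. In case (b), apply Lemma~\ref{lem:plane} and Corollary~\ref{cor:cubic}, with $B=\PP^1$.
\end{proof}

\subsection{Symmetric powers of rational elliptic surfaces}
We use the standard facts about elliptic surfaces and their Jacobians from \cite[Chapter V]{CD89}. Elliptic surfaces are relatively minimal and need not have a section.

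\begin{corollary}\label{cor:halphen}
Let $X\to\PP^1$ be a rational elliptic surface with generic fibre $C$. For every $m\geq1$, the function field of $\Sym^mC$ is rational over $\CC$.
\end{corollary}

\begin{proof}
By the canonical bundle formula, $X$ has at most one multiple fibre. We may assume that the fibres over $b\neq0$ are not multiple. Each of them has a component of multiplicity one, so $C$ has a point over the completion $k_b$ of $\CC(\PP^1)$ at $b$.

Let $J\to\PP^1$ be the elliptic surface with generic fibre $\Pic^mC$. This curve also has points over the fields $k_b$, so $J$ has no multiple fibres over $b\neq0$. Since $J$ and $X$ have the same Jacobian, $\chi(\mathcal O_J)=\chi(\mathcal O_X)=1$. Write the fibre of $J$ over $0$ as $\mu F_0$, where $\mu\geq1$ is its multiplicity. The canonical bundle formula gives $K_J\sim-F_0$, and $J$ is rational by Castelnuovo's criterion. Like every rational elliptic surface, $J$ has a birational morphism to $\PP^2$. The pushforward of $F_0$ is anticanonical, hence a cubic.

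The Abel--Jacobi map $\Sym^mC\to\Pic^mC$ is a Severi--Brauer scheme, so its class $\alpha\in\Br(\CC(J))$ is unramified along horizontal curves. For $b\neq0$, a $k_b$-point of $C$ provides a Poincar\'e bundle, and so $\alpha$ vanishes over $k_b(\Pic^mC)$. The valuation of a component of the fibre over $b$ extends to this field with ramification index one and the same residue field. By \eqref{eq:restriction}, $\alpha$ is unramified along that component.

Thus the ramification curve of $\alpha$ on $\PP^2$ lies in the image of $F_0$, and Corollary~\ref{cor:cubic} applies.
\end{proof}

\section{Obstructions to stable rationality}\label{sec:converse}

\subsection{Three ramification points}

\begin{lemma}\label{lem:three}
Let $\alpha\in\Br(k(\PP^1))$ have odd prime order $p$. Assume that over some finite extension of $k$ it is ramified at three distinct rational points. Then $Y_\alpha$ is not stably rational over $k$.
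\end{lemma}

\begin{proof}
Stable rationality is preserved by field extensions, so we may assume that the three points $P_1,P_2,P_3$ are defined over $k$. Let $\chi_1,\chi_2,\chi_3\colon\Gamma_k\to\Z/p\Z$ be the residues. They factor through a finite group $G$, in which the union of their kernels has at most $3|G|/p-2<|G|$ elements. Choose $\gamma\in\Gamma_k$ on which no $\chi_i$ vanishes, and replace $k$ by the fixed field of $\gamma$. Now $H^1(k,\Z/p\Z)$ is cyclic of order $p$, and each $\chi_i$ generates it.

Let $Y$ be the base change of $Y_\alpha$ to this field. Choose $f\in k(\PP^1)$ with divisor $P_1-P_2$ and put $\beta=(\chi_1,f)$. We show that $\beta_{k(Y)}$ has zero residue at every discrete valuation $w$ trivial on $k$. By \eqref{eq:symbol} this residue is $w(f)\chi_1|_{k_w}$, so we may assume that $w(f)\neq0$. Then $w$ lies over $P_i$, with $i\in\{1,2\}$, and has ramification index $e=|w(f)|$. Since $\alpha_{k(Y)}=0$, formula \eqref{eq:restriction} gives $e\chi_i|_{k_w}=0$. As $\chi_1$ is a multiple of $\chi_i$, the residue of $\beta$ vanishes.

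Suppose that $\beta_{k(Y)}$ comes from a class $c\in\Br(k)$. By Amitsur's theorem, $\beta-c=j\alpha$ in $\Br(k(\PP^1))$ for some integer $j$. The residue at $P_3$ shows that $p\mid j$. The residue at $P_1$ then gives $\chi_1=0$, a contradiction. Hence $Y$ is not stably rational.
\end{proof}

\subsection{Non-closed fields and irrational ruled surfaces}
The \emph{monodromy group} of $\alpha\in\Br(k(\PP^1))$ is the group of permutations of the geometric ramification points induced by $\Gamma_k$. Its order is prime to $p$ whenever $r(\alpha)<p$. For $k=\CC(B)$, it is the monodromy group of the horizontal part of the ramification curve over $B$.

\begin{corollary}\label{cor:criterion}
Let $\alpha\in\Br(k(\PP^1))$ have odd prime order $p$, and assume that its monodromy group has order prime to $p$. The following are equivalent:
\begin{enumerate}
\item[(i)] $Y_\alpha$ is rational over $k$;
\item[(ii)] $Y_\alpha$ is stably rational over $k$;
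\item[(iii)] $\alpha$ is normalised and $r(\alpha)\leq2$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem~\ref{thm:two} shows that (iii) implies (i), and (i) clearly implies (ii). Assume (ii). Then the $k$-points of $Y_\alpha$ are dense, so some smooth Severi--Brauer fibre over a $k$-point of $\PP^1$ has a $k$-point. Thus $\alpha$ is normalised.

Let $k'$ be the splitting field of the ramification locus. Its degree over $k$ is prime to $p$, so all non-zero residues of $\alpha$ remain non-zero over $k'$. By Lemma~\ref{lem:three}, $r(\alpha)\leq2$.
\end{proof}

\begin{corollary}\label{cor:converse}
Let $B$ be a smooth projective complex curve of positive genus, and let $\alpha$ be as in Corollary~\ref{cor:criterion} with $k=\CC(B)$. Then $Y_\alpha$ is stably birational to $B$ over $\CC$ if and only if $\kappa(\alpha)=-\infty$. In this case $Y_\alpha$ is birational to $B\times\PP^p$.
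\end{corollary}

\begin{proof}
If $\kappa(\alpha)=-\infty$, we apply Theorem~\ref{thm:negative}. Conversely, let $Y_\alpha\times\PP^a\dashrightarrow B\times\PP^b$ be birational. On both sides the general fibres over $B$ are rational, on the left by Tsen's theorem. Every rational map from a rational variety to $B$ is constant, so the birational map induces an automorphism of $B$. After composing with its inverse, we see that $Y_\alpha$ is stably rational over $k$.

By Corollary~\ref{cor:criterion}, $r(\alpha)\leq2$. On a terminal model $S$, a general fibre $F$ over $B$ therefore satisfies $(K_S+\Delta)\cdot F\leq-2/p<0$. As $F$ is nef, $\kappa(\alpha)=-\infty$.
\end{proof}

\begin{remark}
Conic bundles behave differently. They can be rational with $r(\alpha)=3$, and they can be stably rational without being rational \cite{BCSS85}. In the latter examples the monodromy group has even order. We do not know whether similar examples exist for odd $p$ when $p$ divides the order of the monodromy group.
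\end{remark}

\end{document}
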